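# On the size of the isotypic components of simple $(\mathfrak g,\mathfrak k)$-modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak k$ be an arbitrary algebraic reductive subalgebra of a reductive Lie algebra $\mathfrak g$, and let $M$ be a simple $(\mathfrak g,\mathfrak k)$-module, of finite or infinite type. We compute the Gelfand–Kirillov dimension $d(M)$ of the algebra through which $U(\mathfrak g)^{\mathfrak k}$ acts on an isotypic component of $M$. If $\mathfrak g$ is semisimple and $M$ does not occur in a properly cohomologically induced module, then $d(M)=\dim\mathcal O_M-2\dim\mathfrak k$, where $\mathcal O_M$ is the nilpotent orbit of the annihilator of $M$. In general $d(M)$ is given by the corresponding expression for a Levi subalgebra.

Since $M$ has finite type exactly when $d(M)=0$, this is an admissibility theorem for all reductive pairs, with no condition on the minimal $\mathfrak k$-type. It also gives the dimensions of all primitive quotients of $U(\mathfrak g)^{\mathfrak k}$.

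## Introduction

For a symmetric pair $(\mathfrak g,\mathfrak k)$, Harish-Chandra's admissibility theorem says that every simple $(\mathfrak g,\mathfrak k)$-module has finite type. This fails for most other reductive subalgebras, so one has to ask which simple $(\mathfrak g,\mathfrak k)$-modules are generalized Harish-Chandra modules.

Penkov and Zuckerman proved in [PZ1] that, if $\mathfrak k$ contains a regular semisimple element of $\mathfrak g$, a simple module with generic minimal $\mathfrak k$-type has finite type and lies in their fundamental series. For $\mathfrak k\simeq sl(2)$ they weakened the genericity condition in [PZ2], and the equivalence of categories conjectured there was established in [PSZ]. The survey [PZ3] names the non-generic modules of finite type as the main open problem of the subject.

In the present paper we treat all simple $(\mathfrak g,\mathfrak k)$-modules at once. Let $d(M)$ be the Gelfand–Kirillov dimension of the image of $U(\mathfrak g)^{\mathfrak k}$ in the endomorphisms of a non-zero isotypic component of $M$. Put
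$$\kappa(\mathfrak g,\mathfrak k)=\dim\mathfrak k-\dim(\mathfrak k\cap Z(\mathfrak g)).$$
We call $M$ *cuspidal* if it is not a subquotient of a module cohomologically induced from a proper compatible parabolic subalgebra (Definition 1.1).

**Main Theorem.** *Let $M$ be a simple $(\mathfrak g,K)$-module.*

*a) If $M$ is cuspidal, then $d(M)=\dim\mathcal O_M-2\kappa(\mathfrak g,\mathfrak k)$.*

*b) In general, there are a compatible parabolic subalgebra $\mathfrak p=\mathfrak m\oplus\mathfrak n$ and a holonomic cuspidal $(\mathfrak m,K_{\mathfrak m})$-module $E$ such that $M$ has the same annihilator in the Hecke algebra as a simple direct summand of $R^\cdot\Gamma_{K,K_{\mathfrak m}}(L_{\mathfrak p}(E))$, and*
$$d(M)=\dim\mathcal O_E-2\kappa(\mathfrak m,\mathfrak k\cap\mathfrak m).$$

The right-hand side of a) is the naive dimension of the Hamiltonian reduction of $\mathcal O_M$ by $K$. We assume nothing about the moment map, which need not be flat. The central character is arbitrary, and $M$ need not be holonomic.

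In Section 2 we study the annihilators of cohomologically induced modules. In Section 3 we prove that tensoring the Hecke algebra with a simple Harish-Chandra bimodule gives a bimodule which is semisimple modulo induced ones. Section 4 relates $d(M)$ to associated varieties.

The Main Theorem is proved in Section 5. There we deduce the criterion for finite type and the result on primitive ideals of $U(\mathfrak g)^K$. We also show that, under an explicit condition on the central character, finite type depends only on $\dim\mathcal O_M$. In Section 6 we show that cuspidal modules of finite type are projective modulo their annihilators, and that a simple module of finite type determines $(\mathfrak m,E)$ up to conjugation and translation. Section 7 contains examples.

We do not give an explicit list of the cuspidal modules, and we prove uniqueness of $(\mathfrak m,E)$ only in finite type.

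The closest earlier results are the following. Reductions to cuspidal objects are classical for weight modules [F, Ma], for symmetric pairs [V], and for equivariant sheaves on the nilpotent cone [Lu]. Petukhov [P] proved that simple modules of finite type are holonomic, and Lemma 4.2 extends his isotropy argument. Two-sided ideals in Hamiltonian reductions of Weyl algebras were studied in [MV] for tori and in [Lo] for reductive groups. Kitagawa [Ki] applied holonomicity to Zuckerman functors and to $U(\mathfrak g)^K$-modules. Integrality conditions like the one in Corollary 5.5 appear in [MN]. The idea of Section 3 is to compactify a kernel and find parabolic induction on the boundary. It is borrowed from work on Deligne–Lusztig duality [BBK, GY] and on Harish-Chandra bimodules [BFO].

## 1. Notation and preliminary results

### 1.1. Conventions

We work over $\mathbb C$. Let $G$ and $K$ be connected reductive groups, and let $K\to G$ be a homomorphism with finite kernel. A $(\mathfrak g,K)$-module is a $\mathfrak g$-module on which $\mathfrak k$ integrates to $K$. Its isotypic components are denoted by $M[\mu]$, and it has *finite type* if they are finite dimensional.

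This covers the simple $(\mathfrak g,\mathfrak k)$-modules of [PZ2], on which $Z(\mathfrak k)$ may have non-integral weights. To see this, embed $\mathfrak k$ diagonally in $\mathfrak g\oplus Z(\mathfrak k)$ and let the second summand act by a suitable character.

We write $U=U(\mathfrak g)$, with its standard filtration $U_n$. Right modules are identified with left modules by the antipode, and $U$-bimodules with $\mathfrak g\oplus\mathfrak g$-modules. A *constituent* of a module is a simple subquotient, and a constituent of a complex is a constituent of its cohomology. The letter $F$ stands for a finite-dimensional representation of the group under consideration. By $\mathcal V(N)\subset\mathfrak g^*$ we denote the associated variety of a finitely generated module $N$. For simple $M$, the variety $\mathcal V(U/\mathrm{Ann}_UM)$ is the closure of a nilpotent orbit $\mathcal O_M$.

### 1.2. Compatible parabolic subalgebras and the Hecke algebra

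A cocharacter $\beta$ of $K$ defines a *compatible* parabolic subalgebra $\mathfrak p=\mathfrak m\oplus\mathfrak n$. Here $\mathfrak m$ is the centralizer of $h=d\beta(1)$, and $\mathfrak n$ is the sum of the positive eigenspaces of $h$. We regard $\beta$ as part of the datum. Let $\mathsf N=\exp\mathfrak n$, let $K_{\mathfrak m}$ be the centralizer of $\beta$ in $K$, and let $Q\subset K$ be the parabolic subgroup with Lie algebra $\mathfrak k\cap\mathfrak p$.

A module is *$\mathfrak n$-nilpotent* if $\mathfrak n$ acts on it locally nilpotently. If such a module has a central character, then $h$ satisfies a polynomial equation on its $\mathfrak n$-invariants. Hence $h$ acts locally finitely, and the real parts of its eigenvalues are bounded above. In particular the module is *$h$-bounded*, by which we mean that $h-k$ acts bijectively for all integers $k\gg0$.

The simple $\mathfrak n$-nilpotent $(\mathfrak g,K_{\mathfrak m})$-modules are the simple quotients $L_{\mathfrak p}(E)$ of the modules $U\otimes_{U(\mathfrak p)}E$, where $E$ is a simple $(\mathfrak m,K_{\mathfrak m})$-module.

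Let $\mathcal H=R(\mathfrak g,K)$ be the Hecke algebra [KV, Ch. I]. It contains the projectors $e_\mu$ onto the $K$-types, and $(\mathfrak g,K)$-modules are the $\mathcal H$-modules with $M=\bigoplus e_\mu M$. The letter $e$ denotes a finite sum of distinct $e_\mu$. The $e_\mu$ generate $\mathcal H$ as a $U$-bimodule, and its sub-bimodules are its two-sided ideals. The $U$-module $\mathcal He_\mu$ is finitely generated. The filtration of $e_\mu\mathcal He_\nu$ coming from $U_n$ is good for both the left and the right action of $U^K$.

### 1.3. Zuckerman functors

Let $J\to G$ be a homomorphism with finite kernel from a connected algebraic group. We let $\mathfrak g$ act on $\mathbb C[J]\otimes N$ by $(xf)(j)=(\mathrm{Ad}(j^{-1})x)f(j)$. The derived functors of the functor $\Gamma_J$ of $J$-finite vectors, and of the relative functor $\Gamma_{K,K_{\mathfrak m}}$, are computed by the complexes of $\mathfrak g$-modules
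$$\mathbf R_J(N)=\mathrm{Hom}(\Lambda^\cdot\mathfrak j,\mathbb C[J]\otimes N),\qquad \mathbf R_{K,K_{\mathfrak m}}(N)=\mathrm{Hom}_{K_{\mathfrak m}}(\Lambda^\cdot(\mathfrak k/\mathfrak k\cap\mathfrak m),\mathbb C[K]\otimes N).$$
These are de Rham complexes on $J$ and on $K/K_{\mathfrak m}$. Evaluation at $1$ gives a morphism $\mathbf R_J(N)\to N$. We use the following facts [KV, MP].

**(Z1)** A two-sided ideal of $U$ which kills $N$ kills $\mathbf R_J(N)$, and $\mathbf R_J$ commutes with $F\otimes(\cdot)$. Moreover,
$$\mathcal H\otimes^L_UN\simeq\mathbf R_K(N)[\dim K],\qquad R^i\Gamma_K(N)=\bigoplus_\mu\mathrm{Ext}^i_U(\mathcal He_\mu,N).$$
If $N$ is a $(\mathfrak g,K)$-module, then $R^\cdot\Gamma_K(N)=N\otimes H^\cdot(\mathfrak k)$.

**(Z2)** There is a spectral sequence $R^p\Gamma_{K,K_{\mathfrak m}}R^q\Gamma_{K_{\mathfrak m}}(N)\Rightarrow R^{p+q}\Gamma_K(N)$. If $N$ is a $(\mathfrak g,K_{\mathfrak m})$-module, it follows that $\mathbf R_K(N)$ and $\mathbf R_{K,K_{\mathfrak m}}(N)$ have the same constituents: consider the least $p$ in which a given constituent occurs.

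**Definition 1.1.** A $(\mathfrak g,K)$-module is *induced* if it is a subquotient of some $R^i\Gamma_K(N)$, where $N$ has a central character and is $\mathfrak n$-nilpotent for a compatible $\mathfrak p\ne\mathfrak g$. A simple $(\mathfrak g,K)$-module is *cuspidal* if it is not induced.

By (Z2), for simple modules one may use $(\mathfrak g,K_{\mathfrak m})$-modules $N$ and the functors $R^i\Gamma_{K,K_{\mathfrak m}}$ instead.

### 1.4. Holonomic modules

A finitely generated module is *holonomic* if it is killed by an ideal of finite codimension in the center of $U$, and its associated variety meets every nilpotent orbit in an isotropic subvariety. Let $X$ be the flag variety of $G$. We take the twists $\lambda$ of the sheaves $\mathcal D_\lambda$ to be dominant, so that $\Gamma(X,\cdot)$ is exact. The following facts are known [BB1, Lo, Ki].

**(H1)** Holonomic modules have finite length. A simple holonomic module $N$ with central character $\lambda$ equals $\Gamma(X,\mathcal N)$ for a unique simple holonomic $\mathcal D_\lambda$-module $\mathcal N$. The sections of a simple holonomic $\mathcal D_\lambda$-module are simple holonomic or zero. Every component of $\mathcal V(N)$ is the closure of a Lagrangian subvariety of $\mathcal O_N$.

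**(H2)** Holonomicity is preserved by subquotients, extensions, $F\otimes(\cdot)$, $\mathrm{Ext}^i_U(\cdot,U)$, parabolic induction, the functors $R^i\Gamma_J$, and $\mathrm{Tor}^U_i(T,\cdot)$ for a holonomic bimodule $T$. The module $L_{\mathfrak p}(E)$ is holonomic if and only if $E$ is.

Indeed, the first four operations do not enlarge associated varieties, and $\mathcal V(E)\subset\mathcal V(L_{\mathfrak p}(E))$. After derived localization, the other operations are composed of inverse images, tensor products and direct images.

A *Harish-Chandra bimodule* is a bimodule of finite length on which the adjoint action integrates to $G_{\rm ad}$. It is holonomic, and it has a resolution by bimodules of the form $F\otimes U$. Its Gelfand–Kirillov dimension on either side equals that of $U$ modulo its left annihilator. For a primitive ideal $I$, the algebra $U/I$ has a unique minimal non-zero ideal, which is a simple Harish-Chandra bimodule [J].

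We also need three theorems.

**(T1)** (Mochizuki [Mo].) Let $f$ be a projective morphism of smooth varieties and $\mathcal F$ a semisimple holonomic $\mathcal D$-module. Then the modules $\mathcal H^if_*\mathcal F$ are semisimple, and a relatively ample class gives isomorphisms $\mathcal H^{-i}f_*\mathcal F\simeq\mathcal H^if_*\mathcal F$. By Deligne's criterion, $f_*\mathcal F$ is the direct sum of its shifted cohomology modules.

We apply (T1) to maps $f\times\mathrm{id}_X$ and to modules twisted along $X$. This case follows by pulling back along $G\to X$, which is smooth with connected fibers and trivializes the twist.

**(T2)** (Beilinson–Bernstein [BB2].) A non-zero finitely generated $\mathfrak g$-module has non-zero coinvariants for the nilradical of some Borel subalgebra.

**(T3)** (See [Le].) For a finitely generated module $N\neq0$, the least $j$ with $\mathrm{Ext}_U^j(N,U)\ne0$ is $j(N)=\dim\mathfrak g-\mathrm{GKdim}\,N$. For all $q$ one has $\mathrm{GKdim}\,\mathrm{Ext}^q_U(N,U)\le\dim\mathfrak g-q$. For $j=j(N)$, the kernel of the natural map $N\to\mathrm{Ext}^j(\mathrm{Ext}^j(N,U),U)$ has smaller Gelfand–Kirillov dimension than $N$.

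## 2. On the annihilators of cohomologically induced modules

Fix a compatible $\mathfrak p$. A $Q$-equivariant $\mathcal D_\lambda$-module $\mathcal L$ on $X$ determines a $K$-equivariant module $\widetilde{\mathcal L}$ on $K\times^QX\simeq K/Q\times X$, which we call its *spread*. Every $K$-equivariant module on this variety is a spread. If $p$ is the projection to $X$, then
$$R\Gamma(X,p_*\widetilde{\mathcal L})\simeq\mathbf R_{K,K_{\mathfrak m}}(\Gamma(X,\mathcal L))[\dim K/Q].\tag{1}$$
To see this, pull back along the affine space bundle $K/K_{\mathfrak m}\to K/Q$. This changes the direct image only by a shift. Since $K/K_{\mathfrak m}$ is affine, the direct image is then given by the de Rham complex of 1.3.

**Lemma 2.1.** *If $E$ is simple and holonomic, then $\mathbf R_{K,K_{\mathfrak m}}(L_{\mathfrak p}(E))$ is isomorphic, in the derived category of $\mathfrak g$-modules, to a finite direct sum of shifted simple holonomic modules.*

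*Proof.* The simple $\mathcal D_\lambda$-module with sections $L_{\mathfrak p}(E)$ is a quotient of $\mathcal D_\lambda\otimes_UL_{\mathfrak p}(E)$, so it is $Q$-equivariant. Its spread is simple. Apply (T1) and (1). $\square$

In particular, the semisimplicity asserted in Conjecture 7.4 of [PZ2] is a consequence of the decomposition theorem.

In the next two statements, $K$ and $\mathfrak n$ act on bimodules from the left.

**Lemma 2.2.** *Let $C$ be a bounded complex of bimodules with holonomic cohomology. There is a morphism $C\to C_{\mathfrak n}$ in the derived category such that $C_{\mathfrak n}$ is bounded with holonomic $\mathfrak n$-nilpotent cohomology, and every morphism from $C$ to a bounded complex with $\mathfrak n$-nilpotent cohomology factors through $C_{\mathfrak n}$.*

*Proof.* Put $U^e=U\otimes U^{op}$ and $C^*=R\mathrm{Hom}_{U^e}(C,U^e)$. Let $C_{\mathfrak n}=(\mathbf R_{\mathsf N}(C^*))^*$, with the morphism dual to $\mathbf R_{\mathsf N}(C^*)\to C^*$. Its cohomology is holonomic by (H2).

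An $\mathfrak n$-nilpotent module has a resolution by direct sums of modules $U^e\otimes_{U(\mathfrak n)}F$, with $F$ a representation of $\mathsf N$. The sums can be taken finite if the module is finitely generated. The dual of $U^e\otimes_{U(\mathfrak n)}F$ is a shifted module of the same form. Hence $C_{\mathfrak n}$ has $\mathfrak n$-nilpotent cohomology.

The map $\mathbf R_{\mathsf N}(C^*)\to C^*$ is an isomorphism on $\mathfrak n$-cohomology, since $\mathsf N$ is an affine space. By Poincaré duality it is an isomorphism on $\mathfrak n$-homology. By the resolutions above, it remains an isomorphism after applying $(\cdot)\otimes^L_{U^e}Y$, for any bounded $Y$ with $\mathfrak n$-nilpotent cohomology. This means that $R\mathrm{Hom}(C_{\mathfrak n},Y)\simeq R\mathrm{Hom}(C,Y)$. $\square$

**Proposition 2.3.** *Let $N$ be an $h$-bounded $\mathfrak g$-module with a central character, and let $\mathfrak a\subset\mathcal H$ be the annihilator of $R^\cdot\Gamma_K(N)$. Then the bimodule $\mathcal H/\mathfrak a$ has finite length. Each of its constituents is, up to shift, a direct summand of $\mathbf R_{K,K_{\mathfrak m}}(L)$ for a simple holonomic $\mathfrak n$-nilpotent bimodule $L$.*

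*Proof.* Choose a finite injective resolution $N\to I^\cdot$ and put $Y=\Gamma_K(I^\cdot)$. The action of $\mathcal H$ on $Y$ gives a morphism of complexes of bimodules
$$\alpha:\mathcal H\to\Theta:=\mathrm{Hom}^\cdot_{\mathbb C}(Y,I^\cdot)\simeq\mathrm{Hom}^\cdot_{\mathbb C}(Y,N).$$
Consider the induced map $\mathcal H=\Gamma_K(\mathcal H)\to H^0\mathbf R_K(\Theta)$. Composed with evaluation at a cocycle $y\in Y^i$, it sends $a$ to the class of $ay$ in $H^i(Y)=R^i\Gamma_K(N)$. Its kernel is therefore contained in $\mathfrak a$.

Let $U_\chi$ be the central quotient of $U$ acting on $N$. Then $\alpha$ factors through $U_\chi\otimes^L_U\mathcal H$, whose cohomology is holonomic by (Z1) and (H2). Write $\mathbf R_\beta$ for the functor $\mathbf R_J$ with $J$ the image of $\beta$. Since $\mathcal H$ is a $J$-module, $\alpha$ factors as
$$\mathcal H\to C:=\mathbf R_\beta(U_\chi\otimes^L_U\mathcal H)\to\mathbf R_\beta(\Theta)\to\Theta .$$

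The operator $h-k$ is bijective on $\mathrm{Hom}^\cdot_{\mathbb C}(Y,N)$ for $k\gg0$. Hence the weights of $h$ in the cohomology of $\mathbf R_\beta(\Theta)$ are bounded above, and this cohomology is $\mathfrak n$-nilpotent. By Lemma 2.2, $\alpha$ factors through $C_{\mathfrak n}$.

It follows that $\mathcal H/\mathfrak a$ is a subquotient of $H^0\mathbf R_K(C_{\mathfrak n})$. The functors $R^q\Gamma_{K_{\mathfrak m}}$ preserve holonomicity and $\mathfrak n$-nilpotence. So the claim follows from (Z2) and Lemma 2.1, applied to $\mathfrak g\oplus\mathfrak g$. $\square$

**Corollary 2.4.** *a) A simple holonomic induced module is a constituent of $\mathbf R_{K,K_{\mathfrak m}}(L_{\mathfrak p}(E))$ for some $\mathfrak p\ne\mathfrak g$ and some simple holonomic $E$.*

*b) If $M$ is cuspidal, then $\mathrm{Ann}_{\mathcal H}M$ does not contain the annihilator of any induced left or right module.*

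*Proof.* Suppose that the ideal $\mathfrak a$ of Proposition 2.3 kills a simple module $M$. Then $M$ is a quotient of $(\mathcal H/\mathfrak a)\otimes_UM$, hence a constituent of $T\otimes_UM$ for a constituent $T$ of $\mathcal H/\mathfrak a$. By the proposition, $M$ is a constituent of
$$\mathbf R_{K,K_{\mathfrak m}}(L)\otimes_U^LM=\mathbf R_{K,K_{\mathfrak m}}(L\otimes_U^LM),$$
and thus of $\mathbf R_{K,K_{\mathfrak m}}(\mathrm{Tor}_j^U(L,M))$ for some $j$. The module $\mathrm{Tor}_j^U(L,M)$ is $\mathfrak n$-nilpotent, has a central character, and is holonomic if $M$ is. This proves a), and b) for left modules.

An induced right module is a subquotient of some $\mathrm{Tor}^U_i(N,\mathcal H)$, where $N$ is an $\mathfrak n$-nilpotent right module with a central character. The $K$-finite dual of $\mathrm{Tor}^U_i(N,\mathcal H)$ has the same annihilator, and by (Z1) it equals $R^i\Gamma_K(N^*)$. The full dual $N^*$ is $(-h)$-bounded, so the same argument applies with $\beta^{-1}$ in place of $\beta$. $\square$

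For a simple $(\mathfrak g,K)$-module $M$ put $A=\mathcal H/\mathrm{Ann}_{\mathcal H}M$. This is a quotient of the holonomic bimodule $\mathcal H\otimes_UU_\chi$, so it has finite length. Since $A$ is prime, it has a unique minimal non-zero ideal $S=S(M)$. It is a simple holonomic bimodule with $S^2=S$, and $Sm=M$ for every non-zero $m\in M$.

**Proposition 2.5.** *a) The simple $(\mathfrak g,K)$-modules with a given central character have only finitely many annihilators in $\mathcal H$.*

*b) Each of these is the annihilator of a simple holonomic $(\mathfrak g,K)$-module.*

*Proof.* a) The ideal $\mathrm{Ann}_{\mathcal H}M$ is the left annihilator of $S(M)$, which is a constituent of $\mathcal H\otimes_UU_\chi$.

b) Apply (T2) to a non-zero right module $e_\mu S$. We obtain a Verma module $N$, for some Borel subalgebra, with $Y=S\otimes_UN\ne0$. The module $Y$ is holonomic and $SY=Y$. A simple quotient of $Y$ is an $A$-module not killed by $S$, so it is faithful over $A$. $\square$

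## 3. On the Hecke algebra modulo induced modules

We call a simple bimodule a *boundary bimodule* if it is induced both as a left module and as a right module.

**Theorem 3.1.** *Assume $\mathfrak k\cap Z(\mathfrak g)=0$, and let $B$ be a Harish-Chandra bimodule.*

*a) If $B$ is simple, there are a finite direct sum $C$ of shifted simple bimodules and a morphism $C\to\mathcal H\otimes^L_UB$ whose cone has only boundary constituents. In particular, the quotient of $\mathcal H\otimes_UB$ by its socle has only boundary constituents.*

*b) For $i>0$, the bimodule $\mathrm{Tor}_i^U(\mathcal H,B)$ has only boundary constituents.*

*The same statements hold for $B\otimes^L_U\mathcal H$.*

*Proof.* The last assertion follows by symmetry. In b) we may assume that $B$ is simple.

*Step 1: compactification.* Write $B=\Gamma(X\times X,\mathcal B)$, where $\mathcal B$ is simple holonomic and equivariant for the diagonal action of $G$. Let $\mathcal F$ be the pullback of $\mathcal B$ under
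$$K\times X\times X\to X\times X,\qquad(k,x,y)\mapsto(k^{-1}x,y).$$
It is simple, and it is equivariant for the action $(a,b)(k,x,y)=(akb^{-1},ax,by)$ of $K\times K$. By 1.3, the derived sections of its direct image under the projection to $X\times X$ are $\mathcal H\otimes^L_UB$.

By our assumption, the map $\iota:K\to G_{\rm ad}$ is finite. Let $j:G_{\rm ad}\to\overline G$ be the wonderful compactification [DP]. We use the same letters for the products of these maps with $X\times X$. As $j$ is affine, there is an exact sequence of $K\times K$-equivariant holonomic modules on $\overline G\times X\times X$,
$$0\to j_{!*}\iota_*\mathcal F\to j_*\iota_*\mathcal F\to\mathcal Q\to0 .$$
Let $p$ be the projection to $X\times X$, and put $C=R\Gamma(p_*j_{!*}\iota_*\mathcal F)$. By (T1), $C$ is a direct sum of shifted simple bimodules and $H^{-i}(C)\simeq H^i(C)$. We have a triangle
$$C\to\mathcal H\otimes^L_UB\to R\Gamma(p_*\mathcal Q)\to .\tag{2}$$

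The module $\mathcal Q$ is supported over the boundary of the closure of $\iota(K)$. By the Cartan decomposition of $K(\mathbb C((t)))$, this boundary is the union of the $K\times K$-orbits of the points $g_\beta=\lim_{t\to\infty}\iota\beta(t)$. Here $\beta$ runs over the non-trivial cocharacters of a maximal torus of $K$. The point $g_\beta$ depends only on $\mathfrak p$, so there are finitely many orbits. Moreover $\mathfrak p\neq\mathfrak g$.

*Step 2: equivariance on the boundary.* Fix $\beta$. Choose a maximal torus $\mathsf T\subset G_{\rm ad}$ containing $\iota\beta$, and opposite maximal unipotent subgroups $\mathsf U^\pm$ normalized by $\mathsf T$, with $\beta$ dominant for $\mathsf U^+$. The point $g_\beta$ lies in the open cell
$$\Omega\simeq\mathsf U^+\times\overline{\mathsf T}\times\mathsf U^-\subset\overline G,$$
where $\overline{\mathsf T}$ is the affine space whose coordinates are the inverses of the simple roots.

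For $g=u^+tu^-\in\Omega\cap G_{\rm ad}$, consider the homomorphism $\varphi_g:\mathsf N\to G$, $n\mapsto g^{-1}ng$. The group $\mathsf U^+$ normalizes $\mathsf N$, and conjugation by $t^{-1}$ scales a root subgroup by $\alpha(t)^{-1}$. Hence $\varphi_g$ extends regularly to all $g\in\Omega$, and $\varphi_{g_\beta}$ is trivial. So $\mathsf N$ acts on $\Omega\times X\times X$ by
$$n\cdot(g,x,y)=(g,\,nx,\,\varphi_g(n)y).$$
This action lifts to the base affine spaces, so it is compatible with the twists.

Over $G_{\rm ad}$, the map $(g,x,y)\mapsto(g^{-1}x,y)$ carries the action of $n$ to the diagonal action of $\varphi_g(n)$. Since $\mathcal B$ is $G$-equivariant, $\iota_*\mathcal F$ is $\mathsf N$-equivariant over $\Omega\cap G_{\rm ad}$. Therefore $j_*\iota_*\mathcal F$ and its quotient $\mathcal Q$ are $\mathsf N$-equivariant over $\Omega$. In particular, the $!$-restriction of $\mathcal Q$ to $\{g_\beta\}\times X\times X$ has cohomology which is equivariant for $\mathsf N$ acting on the first factor alone.

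*Step 3: the contribution of an orbit.* Let $O$ be the $K\times K$-orbit of $g_\beta$, and let $\mathcal Q_O$ be the $!$-restriction of $\mathcal Q$ to $O\times X\times X$. The stabilizer of $g_\beta$ in $G\times G$ lies in the product of the two opposite parabolic subgroups defined by $\beta$. So there is a map
$$q:O\to K/Q,\qquad(a,b)g_\beta\mapsto aQ,$$
whose fiber over the base point is $O_1=(Q\times K)g_\beta$.

The group $Q$ normalizes $\mathsf N$. By Step 2, the $!$-restriction of $\mathcal Q$ over each point of $O_1$ therefore has $\mathsf N$-equivariant cohomology. For a unipotent group, this property says that the averaging morphism $\mathrm{Av}_{\mathsf N}\to\mathrm{id}$ is an isomorphism. Averaging commutes with $!$-restriction to points of $O_1$ and with direct image along $O_1$, and a holonomic complex with zero $!$-fibers vanishes. Hence the direct image along $O_1$ has $\mathsf N$-equivariant cohomology.

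By base change, the cohomology modules of $q_*\mathcal Q_O$ are spreads of $\mathsf N$-equivariant holonomic modules. By (1) and (Z2), every constituent of $R\Gamma(p_*\mathcal Q_O)$ is induced as a left module. Exchanging the two factors and replacing $\beta$ by $\beta^{-1}$, we see that it is also induced as a right module.

The complex $p_*\mathcal Q$ is a successive extension of the complexes $p_*\mathcal Q_O$. This proves a).

*Step 4.* The middle term of (2) has no cohomology in positive degrees. Hence $H^i(C)$ has only boundary constituents for $i>0$. The same is then true of $H^{-i}(C)\simeq H^i(C)$, and b) follows from (2). $\square$

## 4. On the invariant $d(M)$

For any $(\mathfrak g,K)$-module $Y$ set
$$d(Y)=\sup_e\ \limsup_{n\to\infty}\ \log_n\dim\{\,eue|_Y : u\in U_n\}.$$
This number depends only on $\mathrm{Ann}_{\mathcal H}Y$, and it does not increase when the annihilator grows. Proposition 4.3 will show that for simple modules it agrees with the definition in the Introduction.

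**Lemma 4.1.** *Each of the following operations does not increase $d$:*

*a) $Y\mapsto F\otimes Y$;*

*b) $E\mapsto L_{\mathfrak p}(E)$, from simple $(\mathfrak m,K_{\mathfrak m})$-modules to $(\mathfrak g,K_{\mathfrak m})$-modules;*

*c) $R^i\Gamma_{K,K_{\mathfrak m}}$;*

*d) $Y\mapsto H^j(\mathfrak n,Y)$, from $(\mathfrak g,K)$-modules to $(\mathfrak m,K_{\mathfrak m})$-modules.*

*Proof.* In each case we fix an idempotent for the new module. We show that the corresponding compression of an element $u$ of degree at most $n$ depends linearly on an element of $F'\otimes e'U_{n+c}e'$ acting on the old module. Here the finite-dimensional space $F'$, the idempotent $e'$ and the constant $c$ are independent of $n$.

a) We have $e(F\otimes Y)\subset F\otimes e'Y$ for some $e'$, and $u$ acts through $\mathrm{End}F\otimes U_n$.

b) Finitely many isotypic components of $U\otimes_{U(\mathfrak p)}E=U(\bar{\mathfrak n})\otimes E$ lie in $F\otimes E$, where $\bar{\mathfrak n}$ is opposite to $\mathfrak n$ and $F$ is a finite sum of $h$-eigenspaces of $U(\bar{\mathfrak n})$. The compression of $u$ to $F\otimes E$ lies in $\mathrm{End}F\otimes U_{n+c}(\mathfrak m)$. Now argue as in a).

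c) The complex $e\mathbf R_{K,K_{\mathfrak m}}(N)$ lies in $\Lambda^\cdot(\mathfrak k/\mathfrak k\cap\mathfrak m)^*\otimes e\mathbb C[K]\otimes e'N$ for some $e'$, and $u$ acts through $\mathbb C[K]\otimes U_n$.

d) Fix an idempotent $f$ for $K_{\mathfrak m}$ and put $C=f(\Lambda^\cdot\mathfrak n^*\otimes Y)$. Decompose $C=\bigoplus C_\mu$ according to the $K$-types of $Y$. Choose a $K_{\mathfrak m}$-stable complement $\mathfrak n'$ to $\mathfrak n\cap\mathfrak k$ in $\mathfrak n$, and grade $C$ by the degree in $\mathfrak n'^*$.

The differential is $\partial_0+\partial'$, where $\partial_0$ is the differential for $\mathfrak n\cap\mathfrak k$. The part $\partial_0$ preserves this grading and each $C_\mu$. The part $\partial'$ raises the grading and changes $\mu$ by a bounded amount. By Kostant's theorem, $(C_\mu,\partial_0)$ is acyclic for all $\mu$ outside a finite set.

The grading is finite, so we can correct a cocycle by coboundaries one degree at a time. This gives $e$ and $e'$ such that every cocycle is cohomologous to one in $eC$, and every cocycle killed by $e'$ is a coboundary. For $u\in U_n(\mathfrak m)$, the action of $fuf$ on cohomology is therefore determined by the operator $e'fufe$ on $C$. Finally, $u$ acts on cochains through $\mathrm{End}(\Lambda^\cdot\mathfrak n^*)\otimes U_n$, and $f$ commutes with $e$ and $e'$. $\square$

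Let $\pi:\mathfrak g^*\to\mathfrak g^*/\!/K$ be the quotient map. We write $\omega$ for the symplectic form on any coadjoint orbit.

**Lemma 4.2.** *Let $\mathcal O$ be a nilpotent orbit and $Y\subset\mathcal O\cap\mathfrak k^\perp$ a smooth irreducible subvariety. Then the generic rank of $\omega|_Y$ is at most $\dim\pi(Y)$.*

*Proof.* We may replace $Y$ by any smooth irreducible variety dominating it, and we write $y:Y\to\mathcal O$ for the resulting map. The moment map of $K$ vanishes on $\mathfrak k^\perp$. Hence
$$(ky)^*\omega=y^*\omega\quad\text{for every morphism }k:Y\to K.\tag{3}$$

By the Hilbert–Mumford criterion, every point has a $K$-conjugate which is contracted, by a cocharacter of a fixed maximal torus, to a point with closed $K$-orbit. There are countably many such cocharacters. Using (3) and replacing $Y$, we may therefore assume that $y_0=\lim_{t\to0}\beta(t)y$ exists for a single $\beta$. We may also assume that the values of $y_0$ have closed $K$-orbits and lie in a single $G$-orbit.

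The Springer map $T^*X\to\mathfrak g^*$ is proper. After another replacement, $y$ lifts to a map $\tilde y:Y\to T^*X$, and $\beta(t)\tilde y$ extends to a morphism $\mathbb A^1\times Y\to T^*X$. By the analogue of (3), the symplectic form of $T^*X$ pulls back to a form coming from $Y$ on $\mathbb G_m\times Y$, and hence on all of $\mathbb A^1\times Y$. On any subvariety lying over a nilpotent orbit, the form of $T^*X$ is the pullback of $\omega$. Comparing $t=1$ with $t=0$ gives $y^*\omega=y_0^*\omega$.

Points of $y_0(Y)$ with the same image under $\pi$ are $K$-conjugate. Choose a subvariety $Y_1\subset y_0(Y)$ of dimension $\dim\pi(Y)$ which dominates $\pi(Y)$. After a last replacement we have $y_0=ky_1$ with $y_1:Y\to Y_1$. By (3), $y^*\omega=y_1^*\omega$, and this form has rank at most $\dim Y_1$. $\square$

**Proposition 4.3.** *Let $M$ be a simple $(\mathfrak g,K)$-module and $S=S(M)$.*

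*a) For every $K$-type $\mu$ of $M$, the image $A_\mu$ of $U^K$ in $\mathrm{End}\,M[\mu]$ has Gelfand–Kirillov dimension $d(M)$. The module $M$ has finite type if and only if $d(M)=0$. In this case $M$ is determined by $\mathrm{Ann}_{\mathcal H}M$.*

*b) For the left $U$-modules $Se_\mu$ one has*
$$\max_\mu\ \mathrm{GKdim}\,Se_\mu=\tfrac12\big(\dim\mathcal O_M+d(M)\big).$$

*Proof.* a) Let $\mu,\nu$ be $K$-types of $M$, and let $Y$ be $e_\mu Ae_\nu$ or $e_\mu Se_\nu$. Since $Sm=M$ for $m\ne0$, the $(A_\mu,A_\nu)$-bimodule $Y$ is faithful on both sides. It has a filtration which is good on both sides. So $A_\mu$ and $A_\nu$ embed in finite direct sums of copies of $Y$, and $A_\mu$, $A_\nu$ and $Y$ have the same Gelfand–Kirillov dimension.

The $n$-th filtered piece of $eAe$ is spanned by the products of $eU_ne$ with the finite-dimensional algebra $eU(\mathfrak k)e$. So this common dimension is $d(M)$.

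It vanishes exactly when all the algebras $eAe$ are finite dimensional, that is, when $M$ has finite type. The non-zero $eAe$ are then matrix algebras, which determine the spaces $eM$ and hence $M$.

b) The bimodule $A$ is generated by finitely many $e_\mu$, and these commute with $U^K$. Hence
$$\mathcal V(S)\subset\{(y,y')\in\mathfrak k^\perp\times\mathfrak k^\perp:\pi(y)=\pi(y')\}.\tag{4}$$
Choose a $K\times K$-stable good filtration on the bimodule $S$. Then $(\mathrm{gr}\,S)e_\nu$ is finitely generated over $\mathbb C[\mathfrak g^*]\otimes\mathbb C[\mathfrak g^*]^K$. By (4) it is finitely generated over the first factor. Likewise $e_\mu(\mathrm{gr}\,S)e_\nu$ is finitely generated over $\mathbb C[\mathfrak g^*]^K$. Finitely many of these components generate $\mathrm{gr}\,S$. Together with a), this gives
$$\max_\nu\mathrm{GKdim}\,Se_\nu=\dim\mathrm{pr}_1\mathcal V(S),\qquad d(M)=\dim\pi\,\mathrm{pr}_1\mathcal V(S).$$

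The left and right annihilators of $S$ in $U$ both equal $\mathrm{Ann}_UM$, so $\mathcal O_S=\mathcal O_M\times\mathcal O_M$. By (H1), each component $\Lambda$ of $\mathcal V(S)$ is generically Lagrangian in this product, for the form $(\omega,-\omega)$.

At a general point, let $V$ be the first projection of the tangent space $T\Lambda$. Then $V^\perp=\{v:(v,0)\in T\Lambda\}\subset V$. Therefore
$$\dim\mathrm{pr}_1\Lambda=\tfrac12(\dim\mathcal O_M+r),\qquad r=\dim V/V^\perp=\mathrm{rk}\,\omega|_V.$$
By (4), $d\pi$ kills $V^\perp$, so $\dim\pi\,\mathrm{pr}_1\Lambda\le r$. Lemma 4.2 gives the opposite inequality. Taking the maximum over $\Lambda$ proves b). $\square$

## 5. The dimension formula

We first remove the center. Let $Z$ be the identity component of the preimage of $Z(G)$ in $K$. Choose a connected normal subgroup $K'\subset K$ such that $K'\times Z\to K$ is an isogeny. On a simple $(\mathfrak g,K)$-module $M$ the group $Z$ acts by a character. So $K$ and $K'$ give the same isotypic components and the same $d(M)$. They also have the same compatible parabolic subalgebras, and $\dim K'=\kappa(\mathfrak g,\mathfrak k)$.

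If $M$ is cuspidal for $K$, it is cuspidal for $K'$. Indeed, suppose that $M$ occurs in $R^\cdot\Gamma_{K'}(N)$, where $N$ has a central character. Then $N$ is a $Z$-module with the same character as $M$, and $R^\cdot\Gamma_{K'\times Z}(N)=R^\cdot\Gamma_{K'}(N)\otimes\Lambda^\cdot(\mathrm{Lie}\,Z)^*$. The invariants of the kernel of the isogeny form $R^\cdot\Gamma_K(N)$, and $M$ occurs in them.

**Theorem 5.1.** *If $M$ is cuspidal, then $d(M)=\dim\mathcal O_M-2\kappa(\mathfrak g,\mathfrak k)$.*

*Proof.* We may assume $K=K'$. Put $\kappa=\dim K$, $I=\mathrm{Ann}_UM$ and $c=\dim\mathfrak g-\dim\mathcal O_M$. Let $B$ be the minimal ideal of $U/I$.

Call an $\mathcal H$-module *negligible* if its annihilator is not contained in $\mathrm{Ann}_{\mathcal H}M$. As this ideal is prime, negligible modules are closed under subquotients and extensions. By Corollary 2.4 b), boundary bimodules are negligible on both sides.

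For a bimodule $T$ which is a $(\mathfrak g,K)$-module on the right, put
$$\mathbb D^j(T)=\bigoplus_\mu\mathrm{Ext}^j_U(Te_\mu,U).$$
The right action of $\mathcal H$ on $T$ makes this a left $\mathcal H$-module. It is negligible if $T$ is a boundary bimodule.

*Step 1: $\mathbb D^j(S)$ is negligible for $j\ne c+\kappa$.* Resolve $B$ by bimodules $P_\cdot$ of the form $F\otimes U$, and resolve the left module $U$ by injectives $I^\cdot$. Consider the double complex
$$\bigoplus_\mu\mathrm{Hom}_U(P_\cdot\otimes_U\mathcal He_\mu,I^\cdot)=\Gamma_K\mathrm{Hom}_U(P_\cdot,I^\cdot).$$
The modules $\mathrm{Hom}_U(P_a,I^b)$ are injective. We obtain two spectral sequences of $\mathcal H$-modules with the same abutment:
$$\mathbb D^j(\mathrm{Tor}^U_i(B,\mathcal H))\Rightarrow\mathbb H^{i+j},\qquad R^p\Gamma_K(\mathrm{Ext}^q_U(B,U))\Rightarrow\mathbb H^{p+q}.$$

Each $\mathrm{Ext}^q_U(B,U)$ is a Harish-Chandra bimodule. By Theorem 3.1 b) and (Z1), the terms of the second sequence with $p\ne\kappa$ are negligible. By (T3), the terms with $q<c$ vanish. For $q>c$, the bimodule $\mathrm{Ext}^q_U(B,U)$ has Gelfand–Kirillov dimension less than $\dim\mathcal O_M$. Its left annihilator is then not contained in $I$, so these terms are negligible by (Z1). Thus $\mathbb H^j$ is negligible for $j\ne c+\kappa$.

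By Theorem 3.1 b), the terms of the first sequence with $i>0$ are negligible. Hence $\mathbb D^j(B\otimes_U\mathcal H)$ is negligible for $j\ne c+\kappa$. By Theorem 3.1 a), the same holds with $B\otimes_U\mathcal H$ replaced by its socle.

The multiplication map $B\otimes_U\mathcal H\to A$ is non-zero, so its image contains $S$. Thus $S$ is a constituent of $B\otimes_U\mathcal H$. It is not negligible, so it is not a boundary bimodule. By Theorem 3.1 a) it is a direct summand of the socle. This completes Step 1.

*Step 2: $\mathbb D^j(S)$ is not negligible for $j=\min_\mu j(Se_\mu)$.* Choose $e=e_\mu$ attaining the minimum. The algebra $\mathcal H$ acts on $\mathbb D^j(S)$ through $A$. If this module were negligible, it would therefore be killed by $S$.

For $s\in eSe$, right multiplication by $s$ on $Se$ would then induce zero on $\mathrm{Ext}^j_U(Se,U)$. By (T3), its image would have smaller Gelfand–Kirillov dimension than $Se$. But $SeS=S$, so the finitely generated module $Se$ is a finite sum of such images. This is a contradiction.

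The two steps give $\min_\mu j(Se_\mu)=c+\kappa$, that is,
$$\max_\mu\mathrm{GKdim}\,Se_\mu=\dim\mathcal O_M-\kappa.$$
Proposition 4.3 b) now yields $d(M)=\dim\mathcal O_M-2\kappa$. $\square$

A *cuspidal datum* is a pair $(\mathfrak p,E)$, where $\mathfrak p$ is compatible, possibly equal to $\mathfrak g$, and $E$ is a holonomic cuspidal $(\mathfrak m,K_{\mathfrak m})$-module. We put
$$\mathcal I(\mathfrak p,E)=R^\cdot\Gamma_{K,K_{\mathfrak m}}(L_{\mathfrak p}(E)),\qquad\delta(\mathfrak p,E)=\dim\mathcal O_E-2\kappa(\mathfrak m,\mathfrak k\cap\mathfrak m).$$
By Lemma 2.1, $\mathcal I(\mathfrak p,E)$ is semisimple of finite length.

**Theorem 5.2.** *a) For every cuspidal datum, $d(\mathcal I(\mathfrak p,E))\le\delta(\mathfrak p,E)$.*

*b) Let $M$ be a simple holonomic $(\mathfrak g,K)$-module. Then $M$ is a direct summand of $\mathcal I(\mathfrak p,E)$ for a cuspidal datum with $d(M)=\delta(\mathfrak p,E)$. One can choose $E$ to be a constituent of some $F\otimes H^j(\mathfrak n,M)$.*

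*c) Every simple $(\mathfrak g,K)$-module $M$ has the same annihilator in $\mathcal H$ as a simple summand of some $\mathcal I(\mathfrak p,E)$ with $d(M)=\delta(\mathfrak p,E)$.*

*Proof.* Part a) follows from Lemma 4.1 b), c) and Theorem 5.1. Part c) follows from b) and Proposition 2.5 b). It remains to prove b).

Choose $\mathfrak p$ of least dimension such that $M$ is a constituent of $\mathbf R_{K,K_{\mathfrak m}}(L)$, where $L=L_{\mathfrak p}(E)$ for some simple holonomic $E$. The choice $\mathfrak p=\mathfrak g$, $\beta=1$ is always available. Let $\mathcal M$ and $\mathcal L$ be the simple $\mathcal D_\lambda$-modules with sections $M$ and $L$. By (T1), $\mathcal M$ is a direct summand of some $p_*\widetilde{\mathcal L}[i]$.

*Step 1: choice of $E$.* Since $p$ is proper, the projection $p_*\widetilde{\mathcal L}[i]\to\mathcal M$ corresponds to a morphism $\widetilde{\mathcal L}[i]\to p^!\mathcal M$. Its source is equivariant for the unipotent group scheme over $K/Q$ with fiber $k\mathsf Nk^{-1}$ at $kQ$. So it factors through the averaging $\mathrm{Av}(p^!\mathcal M)$ along this group scheme. Hence $\mathcal M$ is a direct summand of $p_*\mathrm{Av}(p^!\mathcal M)$.

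The cohomology modules of $\mathrm{Av}(p^!\mathcal M)$ are the spreads of those of $\mathrm{Av}_{\mathsf N}\mathcal M$, whose sections are the modules $R^j\Gamma_{\mathsf N}(M)$. Without changing $\mathfrak p$, we may therefore assume that $L$ is a constituent of some $R^j\Gamma_{\mathsf N}(M)$. As an $\mathfrak m$-module,
$$R^j\Gamma_{\mathsf N}(M)=\varinjlim_k\ \mathrm{Ext}^j_{\mathfrak n}\big(U(\mathfrak n)/\mathfrak n^kU(\mathfrak n),M\big).$$
So $E$ is a constituent of some $F\otimes H^j(\mathfrak n,M)$. Lemma 4.1 now gives $d(E)\le d(M)\le d(L)\le d(E)$.

*Step 2: $E$ is cuspidal.* Suppose not. By Corollary 2.4 a), there is a proper compatible parabolic subalgebra $\mathfrak m'\oplus\mathfrak u$ of $\mathfrak m$ such that $E$ is a constituent of $\mathbf R_{K_{\mathfrak m},K_{\mathfrak m'}}(N)$, with $N$ holonomic and $\mathfrak u$-nilpotent. Let $\gamma$ be its cocharacter. For $a\gg0$, the cocharacter $\beta^a\gamma$ defines $\mathfrak p'=\mathfrak m'\oplus(\mathfrak u\oplus\mathfrak n)\subsetneq\mathfrak p$.

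The functor $U\otimes_{U(\mathfrak p)}(\cdot)$ commutes with $\mathbf R_{K_{\mathfrak m},K_{\mathfrak m'}}$, by the map $u\otimes f\mapsto(k\mapsto\mathrm{Ad}(k^{-1})u\otimes f(k))$. Hence $L$ is a constituent of $\mathbf R_{K_{\mathfrak m},K_{\mathfrak m'}}(L')$ for a constituent $L'=L_{\mathfrak p'}(E')$ of $U\otimes_{U(\mathfrak p)}N$.

Apply (T1) to $K/Q'\times X\to K/Q\times X$. By (1) for the pair $(\mathfrak g,K_{\mathfrak m})$, a shift of $\widetilde{\mathcal L}$ is a direct summand of the direct image of $\widetilde{\mathcal L'}$. Thus $M$ is a constituent of $\mathbf R_{K,K_{\mathfrak m'}}(L')$, contrary to the choice of $\mathfrak p$.

By Theorem 5.1, $d(M)=d(E)=\delta(\mathfrak p,E)$. $\square$

This completes the proof of the Main Theorem.

**Corollary 5.3** (admissibility theorem). *a) A cuspidal module $M$ satisfies $\dim\mathcal O_M\ge2\kappa(\mathfrak g,\mathfrak k)$. It has finite type if and only if equality holds.*

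*b) A simple $(\mathfrak g,K)$-module has finite type if and only if it is a direct summand of some $\mathcal I(\mathfrak p,E)$ with $\delta(\mathfrak p,E)=0$.*

*Proof.* Combine Theorems 5.1 and 5.2 with Proposition 4.3 a). $\square$

**Corollary 5.4.** *The algebra $U(\mathfrak g)^K$ has finitely many primitive ideals over each pair of central characters of $\mathfrak g$ and $\mathfrak k$. Each of them is the annihilator of $M^K$, where $M$ is a simple summand of a module $\mathcal I(\mathfrak p,E)$ for the diagonal pair $(\mathfrak g\oplus\mathfrak k,K)$. The datum can be chosen so that the primitive quotient has Gelfand–Kirillov dimension $\delta(\mathfrak p,E)$.*

*Proof.* For the diagonal pair and the trivial $K$-type one has $e_0\mathcal He_0\simeq U(\mathfrak g)^K$. So the simple $U(\mathfrak g)^K$-modules are the non-zero spaces $M^K$, with $M$ simple. Apply Propositions 2.5 a) and 4.3 a) and Theorem 5.2 c). $\square$

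Assume now that $\mathfrak k\cap Z(\mathfrak g)=0$. Fix Cartan subalgebras $\mathfrak t\subset\mathfrak h$ of $\mathfrak k$ and $\mathfrak g$, and let $W$ be the Weyl group of $\mathfrak g$. The weights of $\mathfrak t$ in $\mathfrak g$ cut the real span of the cocharacters into a fan. Let $h_1,\dots,h_r\in\mathfrak t$ be the primitive cocharacters on its rays. Let $\mathfrak n_i$ be the corresponding nilradicals, and $\rho_i$ the half-sums of their roots. We call $\lambda\in\mathfrak h^*$ *non-resonant* if
$$(w\lambda-\rho_i)(h_i)\notin\mathbb Z\qquad\text{for all }w\in W\text{ and all }i.$$

**Corollary 5.5.** *Let $\lambda$ be non-resonant. Then every simple $(\mathfrak g,K)$-module $M$ with central character $\lambda$ satisfies $d(M)=\dim\mathcal O_M-2\dim\mathfrak k$. If $I\subset U$ is a maximal ideal with this central character, then $\mathcal H/I\mathcal H$ is a finite direct sum of simple ideals.*

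*Proof.* Suppose that there is a non-zero induced module with central character $\lambda$. By (Z2), there is then a non-zero $\mathfrak n$-nilpotent $(\mathfrak g,K_{\mathfrak m})$-module $N$ with this central character, where $\mathfrak p\neq\mathfrak g$. After conjugation, $h\in\mathfrak t$ and $\mathfrak n\supset\mathfrak n_i$ for some $i$. An eigenvalue of $h_i$ on $N^{\mathfrak n_i}\ne0$ is an integer of the form $(w\lambda-\rho_i)(h_i)$, a contradiction.

So there are no such induced modules. Apply Theorem 5.1, and Theorem 3.1 a) with $B=U/I$. $\square$

## 6. On the modules of finite type

For a simple module $M$ of finite type, let $M^\vee$ be its $K$-finite dual. Then $A=S=M\otimes M^\vee$ by the density theorem. By Corollary 2.4 b), $M^\vee$ is cuspidal if $M$ is. For a $(\mathfrak g,K)$-module $Y$, the space $\mathrm{Ext}^\cdot_{\mathfrak g,K}(Y,M)$ is dual to $H_\cdot(\mathfrak g,K;M^\vee\otimes Y)$. By the Hochschild–Serre spectral sequence, it vanishes if and only if $H_\cdot(\mathfrak g,M^\vee\otimes Y)=0$.

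**Theorem 6.1.** *Let $M$ be a simple module of finite type, and let $I=\mathrm{Ann}_UM$.*

*a) $M$ is cuspidal if and only if $H^\cdot(\mathfrak n,M)=0$ for every compatible $\mathfrak p\ne\mathfrak g$.*

*b) If $M$ is cuspidal, it is projective and injective among the $(\mathfrak g,K)$-modules killed by $I$.*

*c) If $M$ is cuspidal and $H_\cdot(\mathfrak g,M^\vee\otimes Y)\ne0$ for a $(\mathfrak g,K)$-module $Y$, then $M$ is a constituent of some $F\otimes Y$.*

*Proof.* The module $M$ is holonomic by Corollary 5.3 b). If it is not cuspidal, Theorem 5.2 b) gives a compatible $\mathfrak p\ne\mathfrak g$ with $H^\cdot(\mathfrak n,M)\neq0$.

Now let $M$ be cuspidal. We may assume $K=K'$. Let $B$ be the minimal ideal of $U/I$, let $C$ be as in Theorem 3.1 a), and consider
$$C\to\mathcal H\otimes^L_UB\to\mathcal H\otimes_UB\to\mathcal H/I\mathcal H\to S.$$
The map $\mathcal H\otimes_UB\to S$ is onto, and $S$ is not a boundary bimodule. Hence $H^0(C)\to S$ is onto. Since $C$ is a sum of shifted simple bimodules, the composition has a section.

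Thus $\mathcal H/I\mathcal H$ is the direct sum of $S$ and a complementary ideal. This proves b).

Moreover, $S$ is a direct summand of $\mathcal H\otimes_U^LB$. For any $\mathfrak g$-module $Y$, the complex $M\otimes(M^\vee\otimes^L_UY)$ is therefore a direct summand of $\mathcal H\otimes_U^LB\otimes^L_UY$. So if $H_\cdot(\mathfrak g,M^\vee\otimes Y)\ne0$, then $M$ is a constituent of some $\mathbf R_K(\mathrm{Tor}_j^U(B,Y))$. The module $\mathrm{Tor}_j^U(B,Y)$ has a central character and is a subquotient of some $F\otimes Y$.

If $Y$ is a $(\mathfrak g,K)$-module, (Z1) gives c). If $Y=U/U\mathfrak n$, then $F\otimes Y$ is $\mathfrak n$-nilpotent, and cuspidality forces $H_\cdot(\mathfrak n,M^\vee)=0$. Exchanging $M$ and $M^\vee$ and using Poincaré duality, we obtain a). $\square$

**Lemma 6.2.** *If $M$ is cuspidal of finite type, then so is every constituent of $F\otimes M$.*

*Proof.* The module $F\otimes M$ has finite type and finite length. By (Z1), if $Y$ is simple and induced, then all constituents of $F\otimes Y$ are induced. By Theorem 6.1 c) and duality, there are then no extensions in either direction between cuspidal and induced simple modules of finite type.

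So if $F\otimes M$ had an induced constituent, it would have an induced simple submodule $Y$. Then $M$ would be a quotient of $F^*\otimes Y$, which is impossible. $\square$

Let $\sim$ be the equivalence relation on cuspidal modules of finite type generated by passing from $M$ to a constituent of some $F\otimes M$.

**Theorem 6.3.** *Let $M$ and $M_1$ be simple summands of $\mathcal I(\mathfrak p,E)$ and $\mathcal I(\mathfrak p_1,E_1)$, where both data have $\delta=0$. If $\mathrm{Ext}^\cdot_{\mathfrak g,K}(M,M_1)\ne0$, then, after conjugating one datum by $K$, we have $\mathfrak m=\mathfrak m_1$ and $E\sim E_1$. This applies in particular when $M\simeq M_1$.*

*Proof.* Put $L=L_{\mathfrak p}(E)$ and $L_1^\vee=L_{\bar{\mathfrak p}_1}(E_1^\vee)$, where $\bar{\mathfrak p}_1=\mathfrak m_1\oplus\bar{\mathfrak n}_1$ is opposite to $\mathfrak p_1$. By the duality theorem for Zuckerman functors [KV, Ch. III] and Lemma 2.1, shifts of $M$ and $M_1^\vee$ are direct summands of $\mathbf R_{K,K_{\mathfrak m}}(L)$ and $\mathbf R_{K,K_{\mathfrak m_1}}(L_1^\vee)$. The terms of these complexes are direct summands of finite sums of copies of $\mathbb C[K]\otimes L$ and $\mathbb C[K]\otimes L_1^\vee$. Hence
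$$H_\cdot\big(\mathfrak g,(\mathbb C[K]\otimes L_1^\vee)\otimes(\mathbb C[K]\otimes L)\big)\ne0.$$

This is the homology of a bounded complex of free $\mathbb C[K\times K]$-modules of countable rank. The complex is defined over a countable subfield, and it is not acyclic over some residue field of that model. Embedding this residue field in $\mathbb C$, we find a closed point of $K\times K$ at which the fiber is not acyclic. After conjugating $(\mathfrak p,E)$, we may thus assume
$$H_\cdot(\mathfrak g,L_1^\vee\otimes L)\neq0.\tag{5}$$
Any two parabolic subgroups of $K$ share a maximal torus. Conjugating each datum within its own parabolic subgroup does not change the isomorphism classes of $L$ and $L_1^\vee$. So we may also assume that $\beta$ and $\beta_1$ commute.

Suppose $\mathfrak m\not\subset\mathfrak m_1$. Then $\bar{\mathfrak n}_1\cap\mathfrak m$ is the nilradical of a proper compatible parabolic subalgebra of $\mathfrak m$. The $h$-eigenspaces of $L$ are quotients of modules $F\otimes E$. So Lemma 6.2 and Theorem 6.1 a) give $H_\cdot(\bar{\mathfrak n}_1\cap\mathfrak m,L)=0$. Every subalgebra of a nilpotent Lie algebra is subnormal, so $H_\cdot(\bar{\mathfrak n}_1,L)=0$. As $L_1^\vee$ is $\bar{\mathfrak n}_1$-nilpotent, this contradicts (5). By symmetry, $\mathfrak m=\mathfrak m_1$.

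Finally, (5) and the Hochschild–Serre spectral sequence give $H_\cdot(\mathfrak m,\Lambda^\cdot(\mathfrak g/\mathfrak m)\otimes L_1^\vee\otimes L)\ne0$. Hence $H_\cdot(\mathfrak m,E_1'^\vee\otimes E')\ne0$ for some $E_1'\sim E_1$ and $E'\sim E$. By Theorem 6.1 c), $E_1'\sim E'$. $\square$

## 7. Four examples

In this section $\mathfrak g$ is semisimple.

### 7.1. $\mathfrak k$ is a Cartan subalgebra

A cuspidal weight module has finite-dimensional weight spaces if and only if $\dim\mathcal O_M=2\,\mathrm{rk}\,\mathfrak g$. For simple $\mathfrak g$, the minimal orbit has dimension $2h^\vee-2$, where $h^\vee$ is the dual Coxeter number. This exceeds $2\,\mathrm{rk}\,\mathfrak g$ outside types $A$ and $C$, and we recover Fernando's restriction on the type [F].

### 7.2. $\mathfrak k$ is symmetric

Here all simple modules have finite type, and $2\dim\mathfrak k\ge\dim\mathfrak g-\mathrm{rk}\,\mathfrak g$, with equality only for the split form. So cuspidal modules exist only in the split case, and their orbit is the regular one. This agrees with the role of the principal series of split groups in [V].

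### 7.3. $\mathfrak k\simeq sl(2)$

A simple module $M$ is either cuspidal, with $d(M)=\dim\mathcal O_M-6$, or has $d(M)=\dim\mathcal O_E$ for a simple module $E$ over the centralizer $\mathfrak m$ of $\mathfrak t$. A simple module of finite type thus has Gelfand–Kirillov dimension $3$, or is a direct summand of $R^\cdot\Gamma_{\mathfrak k,\mathfrak t}(L_{\mathfrak p}(E))$ with $E$ finite dimensional. The principal series used in Subsections 8.3–8.6 of [PZ2] to show that the reconstruction bounds are sharp all have Gelfand–Kirillov dimension $3$.

### 7.4. $\mathfrak k$ is the diagonal in $\mathfrak k^{\oplus n}$

Here $\mathcal O_M=\mathcal O_1\times\dots\times\mathcal O_n$, and a cuspidal module satisfies
$$d(M)=\sum_i\dim\mathcal O_i-2\dim\mathfrak k .$$
The condition for finite type has the same form as Katz's numerical condition for the rigidity of a local system on the punctured line [Ka].

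For $K=SL(2)$, a central character $(\lambda_1,\dots,\lambda_n)$ is non-resonant when no sum $\pm\lambda_1\pm\dots\pm\lambda_n$ is an integer. Every simple module with such a central character has $d(M)=2m-6$, where $m$ is the number of summands $sl(2)$ which do not act locally finitely on $M$. Hence $m\geq 3$, and $M$ has finite type exactly when $m=3$.
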